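\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Leg}{\mathcal{L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{example}{Example}

\title[Positive Legendrian isotopies and undecidability]{Positive Legendrian
isotopies: a secondary obstruction and undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a closed manifold of dimension at least $2$. We show that a
Legendrian submanifold of $J^1(N)$ which is isotopic to the zero section and
has positive Viterbo numbers need not be the end of a positive isotopy
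starting at the zero section. For $N=S^n$, $n\ge15$, no algorithm decides
whether such an isotopy exists. Both results come from a new obstruction, a
Toda bracket which is quadratic in the continuation morphism of the isotopy.
We give an application to Hofer's distance in $T^*S^n$.
\end{abstract}

\maketitle

\section{Introduction and formulation of the results}

\subsection{}
The graph of a function $f$ on a closed manifold can be pushed upwards onto the
graph of $g$ exactly when $\min(g-f)>0$. Colin, Ferrand and Pushkar \cite{CFP},
and Chernov and Nemirovski \cite{CN}, found that this condition is still
necessary if the graph may turn into a wave front on the way. They attach to
each front some minimax values, which increase during the motion.

\medskip

Suppose now that one end of the motion is itself a wave front. Do the minimax
values, or finer invariants of the same kind, tell us whether the motion
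exists? We show that the minimax values do not, and that in high dimension no
computable invariant does.

\subsection{Positive isotopies}
Let $N$ be a closed connected manifold of dimension $n$. The space
$J^1(N)=T^*N\times\R$ carries the contact form $du-p\,dq$. We denote by $\Leg$
the Legendrian isotopy class of the zero section $j^10$.

\begin{defi}
A Legendrian isotopy is {\em positive} (resp.\ {\em non-negative}) if the
contact form is positive (resp.\ non-negative) on its velocity. We write
$L\preceq L'$ if a non-negative isotopy goes from $L$ to $L'$. Following
\cite{CFP}, we call $L\in\Leg$ {\em positive} if a positive isotopy goes from
$j^10$ to $L$.
\end{defi}

The relation $\preceq$ is a partial order on $\Leg$ \cite{CFP,CN}. It is the
Legendrian counterpart of the order of Eliashberg and Polterovich \cite{EP}.

\medskip

Each $L\in\Leg$ has a generating family $G\colon N\times\R^d\to\R$ quadratic at
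infinity. The {\em Viterbo numbers} of $L$ over a field are the levels $c$ at
which the image of
\[
H_*(\{G\le c\},\{G\ll0\})\longrightarrow H_*(N\times\R^d,\{G\ll0\})
\]
jumps. They do not depend on $G$ \cite{Vi,Th}. The Viterbo numbers of a positive
Legendrian manifold are positive \cite{CFP}.

\begin{example}\label{ex}
For $L\in\Leg$ and a function $h$ on $N$, put
\[
L_h=\{(q,dh-p,h-u):(q,p,u)\in L\}\in\Leg .
\]
The map used here is a contactomorphism which reverses the coorientation and
sends $j^1h$ to $j^10$. Hence $L\preceq j^1h$ if and only if $j^10\preceq L_h$,
and a positive isotopy goes from $L$ to $j^1h$ if and only if $L_h$ is positive.
\end{example}

\subsection{Formulation of results}

\begin{thm}\label{thm1}
Let $\dim N\ge2$ and $\varepsilon>0$. There exists $L\in\Leg$ whose Viterbo
numbers, over every field, lie in $(1-\varepsilon,1+\varepsilon)$, and such that
no non-negative isotopy goes from $j^10$ to $L$.
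\end{thm}

Replacing homology by a generalized homology theory does not help: the minimax
values of the example stay positive.

\medskip

Allais and Arlove \cite{AA} and Nakamura \cite{Na} use the order itself to define
a spectral selector $\ell_-(L)=\sup\{c: j^1c\preceq L\}$ and a distance on
$\Leg$. By Theorem \ref{thm1}, $\ell_-$ is not a Viterbo number. Moreover, the
Viterbo numbers of a sequence in $\Leg$ can all tend to $0$ while the sequence
stays at distance at least $1$ from $j^10$.

\medskip

The next theorem shows that the missing conditions cannot be supplied by any
computable invariant. A polynomial on $S^n\subset\R^{n+1}$ will always have
rational coefficients.

\begin{thm}\label{thm2}
Let $N=S^n$, $n\ge15$. There exists $T\in\Leg$ for which no algorithm decides,
given a polynomial $h$, whether a positive isotopy goes from $T$ to $j^1h$. The
same is true for non-negative isotopies. It remains true if one only considers
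those $h$ for which all the Viterbo numbers of $T_h$ are positive.
\end{thm}

The base is simply connected, $T$ is fixed, and an explicit Legendrian isotopy
from $T$ to $j^1h$ is available. Only the sign of the isotopy is in question.
By the hodograph transform (see \cite{CFP}), Theorems \ref{thm1} and \ref{thm2}
also apply to the class of a fiber of $ST^*\R^{n+1}$.

\medskip

Both theorems rest on the following obstruction. To each $L\in\Leg$ corresponds
a sheaf $F_L$ on $N\times\R$, and a non-negative isotopy from $L_0$ to $L_1$
gives a {\em continuation morphism} $\kappa\colon F_{L_0}\to F_{L_1}$, which is
an isomorphism for $u\gg0$ \cite{GKS}. The existence of such a morphism is a
linear condition. We show that $\kappa$ must also satisfy quadratic equations.
A superscript $-$ denotes the translation $u\mapsto u-\varepsilon$.

\begin{thm}\label{thm3}
Let $\kappa$ be the continuation morphism of a non-negative isotopy from $L_0$
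to $L_1$ in $\Leg$. If $\varepsilon>0$ is small enough, then for every morphism
$\psi\colon F_{L_1}\to F_{L_0}^-$, of any degree, the Toda bracket
$\langle\kappa^-,\psi,\kappa\rangle$ of
\[
F_{L_0}\xrightarrow{\ \kappa\ }F_{L_1}\xrightarrow{\ \psi\ }F_{L_0}^-
\xrightarrow{\ \kappa^-\ }F_{L_1}^-
\]
is defined and equals $\{0\}$.
\end{thm}

In our examples this bracket computes a linking number, and the resulting
quadratic equations can be made to encode any Diophantine equation.

\begin{rem}
Our examples need $n\ge2$, and we do not settle the case $N=S^1$. We have not
tried to optimize the bound $15$. We make no claim about positive {\em loops}.
\end{rem}

\subsection{An application to Hofer's distance}
The manifold $T$ of Theorem \ref{thm2} projects to an embedded Lagrangian
$\Lambda\subset T^*S^n$ which is Hamiltonian isotopic to the zero section.
Viterbo's distance from $\Lambda$ to the graph of $dh$ can be computed to any
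precision, by approximating a generating family by a piecewise linear function.
Hofer's distance $d_H$ behaves differently.

\begin{thm}\label{thm4}
Let $n\ge15$. No algorithm computes, given a polynomial $h$, the number
$d_H(\Lambda,\operatorname{graph}dh)$ with an error at most $1/10$.
\end{thm}

\subsection{Organization of the paper}
Section \ref{sec2} consists of explicit constructions: the examples, and
positive isotopies for some of them. Theorem \ref{thm3} is proved in Section
\ref{sec3} and is applied to the examples in Section \ref{sec4}. Theorems
\ref{thm1} and \ref{thm2} are proved in Section \ref{sec5}, and Theorem
\ref{thm4} in Section \ref{sec6}.

\subsection{Earlier work}
Obstructions to positive isotopies have been obtained from generating families
\cite{Bh,CFP,CN,Sa}, from sheaves \cite{GKS} and from Floer homology \cite{CCD}.
They use a continuation map, or the monotonicity of spectral invariants which
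follows from it. We know of no earlier obstruction of higher order.

Massey products were used in \cite{CEKSW} to distinguish Legendrian knots.
Hofer's and Viterbo's distances are already known to differ for curves in an
annulus, see \cite{Kh,Di}; that result concerns embedded Lagrangians, whereas a
Legendrian isotopy may create double points in $T^*N$. Undecidability entered
symplectic topology through group presentations, in the work of Seidel \cite{Se}
and McLean \cite{Mc}. We use Hilbert's tenth problem instead. The idea of
encoding quadratic equations by cells attached along Whitehead products is taken
from \v{C}adek, Kr\v{c}\'al, Matou\v{s}ek, Vok\v{r}\'inek and Wagner
\cite{CKMVW}.

\section{A family of examples}\label{sec2}

\subsection{The Legendrian manifold $T$}\label{defT}
Write $n=m+d$ with $m,d\ge1$. Fix a chart $U\subset N$, identified with the
whole of $\R^m\times\R^d$, such that $N\setminus U$ has non-empty interior. The
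coordinates are $q=(z,v)$, with $z=(z',z_m)$ and $v=(v_1,v')$. Put
\[
e=(1,0,\dots,0)\in\R^d,\qquad w_1=e,\qquad w_2=-e,\qquad\delta=1/100 .
\]
Choose a smooth compactly supported function $\beta_0\colon\R^m\to[0,1]$ equal
to $1$ on the unit ball. Choose a smooth function $\beta\colon\R^d\to[0,1]$ with
$\beta(0)=1$ and with support in the open ball of radius $\delta$. For $q\in U$
and $w\in\R^d$, set
\begin{align*}
\chi(z,w)&=700\,\beta_0(z)\bigl(\beta(w-w_1)+\beta(w-w_2)\bigr),\\
S(q,w)&=\tfrac12|w-v|^2+\chi(z,w).
\end{align*}

The family $S$ generates the Legendrian manifold
\[
v=w+\partial_w\chi,\qquad p=(\partial_z\chi,\partial_w\chi),\qquad
u=\chi+\tfrac12|\partial_w\chi|^2 .
\]
Its projection to $T^*U$ is an embedding, since $w=v-p_v$. Let
$R_0=2+\max|\partial_w\chi|$. If $|v|\ge R_0$ or $z\notin\supp\beta_0$, the only
critical point of $S(q,\cdot)$ is $w=v$, and the critical value is $0$. So this
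manifold extends by the zero section to a closed Legendrian manifold
$T\subset J^1(N)$. Scaling $\chi$ down to zero shows that $T\in\Leg$.

\medskip

Let $\beta_1\colon\R^d\to[0,1]$ be smooth, compactly supported and equal to $1$
for $|v|\le R_0$. Then
\[
\widetilde S(q,\xi)=\tfrac12|\xi|^2+\beta_1(v)\chi(z,v+\xi),
\]
extended by $\frac12|\xi|^2$ outside $U$, is a generating family of $T$ on
$N\times\R^d$, quadratic at infinity. Over $U$ we identify $w$ with $v+\xi$, so
that $\widetilde S\le S$. The family $h-\widetilde S$ generates $T_h$.

\medskip

The heights of the two bumps of $S$ are the functions
\[
r_j(q)=S(q,w_j)=700\,\beta_0(z)+\tfrac12|v-w_j|^2,\qquad j=1,2 .
\]
They satisfy $r_2-r_1=2v_1$.

\subsection{The function $h_0$}
\begin{defi}
A {\em configuration} consists of a compact polyhedron $K\subset\R^{m-1}$ and of
two families of non-empty compact sets $X_k,Y_k\subset\{|v|\le9\}$, $k\in K$,
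continuous for the Hausdorff distance, with $\dist(X_k,Y_k)\ge3$. A {\em pair of
sections} is a pair of continuous maps $x,y\colon K\to\R^d$ with $x(k)\in X_k$
and $y(k)\in Y_k$.
\end{defi}

Fix a configuration. After a homothety, $K$ has an open neighborhood $O'$ which
lies in the ball of radius $1/2$ and admits a retraction $\varrho\colon O'\to K$.
Choose a smaller open neighborhood $O$ of $K$, and a smooth function $t_0\ge0$ on
$\R^{m-1}$ which vanishes on $O$ and is at least $7$ outside a compact subset of
$O'$. Put
\[
t(z)=t_0(z')+100z_m^2 .
\]
The set $\{t\le6\}\subset\R^m$ is compact, and $\beta_0=1$ on it. Over this set
we let the configuration oscillate across the hyperplane $\{v_1=0\}$:
\[
X(z)=X_{\varrho(z')}+12\cos(\pi t)\,e,\qquad
Y(z)=Y_{\varrho(z')}+12\cos(\pi t)\,e .
\]
Let $X^+=\{q: t\le6,\ \dist(v,X(z))\le1\}$ and
\[
\theta_X=\min\bigl(1,\max(0,2-2\dist(v,X(z)))\bigr).
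\]
Define $Y^+$ and $\theta_Y$ in the same way. The sets $X^+$ and $Y^+$ are
disjoint. On $X^+\cup Y^+$ we have $|v|\le22$ and
\begin{equation}\label{phase}
\begin{aligned}
v_1&>1&&\text{if $|t-2|\le0.1$ or $|t-4|\le0.1$},\\
v_1&<-1&&\text{if $|t-1|\le0.1$ or $|t-3|\le0.1$}.
\end{aligned}
\end{equation}
With $\omega=\min(1,\max(0,2t-9,|v|-60))$, define
\[
h_0=\max\bigl(600+\theta_X(r_1-599)+\theta_Y(r_2-599),\ 1300\,\omega\bigr)
\]
on $\{t\le6\}\subset U$, and $h_0=1300$ on the rest of $N$. This function is
continuous and takes values in $[600,1300]$. It equals $1300$ where $t\ge5$. It
is at least $r_1+1$ where $\theta_X=1$, and at least $r_2+1$ where $\theta_Y=1$.

\medskip

Let $g$ be a function with $g\le h_0+\frac12$ on $U$. Then, over $\{t\le4.5\}$,
\begin{equation}\label{incl}
\begin{aligned}
\{r_1\le g\}&\subset X^+\cup\bigl(Y^+\cap\{v_1\ge-\tfrac34\}\bigr),\\
\{r_2\le g\}&\subset Y^+\cup\bigl(X^+\cap\{v_1\le\tfrac34\}\bigr).
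\end{aligned}
\end{equation}
Indeed, outside $X^+\cup Y^+$ we have $g<700\le r_j$ if $|v|\le60$, and
$g<1301<r_j$ if $|v|\ge60$. On $X^+$ we have $g\le r_1+\frac32$, on $Y^+$ we have
$g\le r_2+\frac32$, and $r_2-r_1=2v_1$.

\subsection{Positive isotopies from sections}
\begin{prop}\label{flex}
Assume that the configuration has a pair of sections $x,y$. Let
$h\ge h_0-\frac14$ be a smooth function on $N$.

{\bf i.} The Viterbo numbers of $T_h$ are bounded below by a positive constant
which does not depend on the field.

{\bf ii.} If $\langle x-y,e\rangle\ge1$ on $K$, then a positive isotopy goes from
$T$ to $j^1h$.
\end{prop}

\begin{proof}
Compose $x$ and $y$ with $\varrho$, add $12\cos(\pi t)e$, and approximate within
$\delta$ by smooth maps. We obtain maps $x(z),y(z)$ on $\{t\le6\}$, of norm at
most $22$. We claim that $S(q,w)\le h_0(q)-\frac12<h(q)$ in each of these cases:
\begin{itemize}
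\item[(a)] $t\le5$, $|w-w_1|\le\delta$ and $|v-x(z)|\le\delta$;
\item[(b)] $t\le5$, $|w-w_2|\le\delta$ and $|v-y(z)|\le\delta$;
\item[(c)] $|w-v|^2\le1100$, and either $t\ge5$ or $|w-w_j|>\delta$ for $j=1,2$.
\end{itemize}
In case (a), $\theta_X=1$ and $S\le700+\frac12(|v-w_1|+\delta)^2\le r_1+\frac14$.
Case (b) is the same. In case (c), $S\le550+\chi$, and either $h_0=1300$ or
$\chi=0$. This proves the claim.

Below, $\zeta(t)\in[0,1]$ is a smooth function equal to $1$ for $t\le5$ and to
$0$ for $t\ge5.5$.

\medskip

{\bf i.} Let $\eta_j(w)\in[0,1]$ be equal to $1$ for $|w-w_j|\le\delta$ and to
$0$ for $|w-w_j|\ge2\delta$. Consider the submanifold $C\subset U\times\R^d$
given by
\[
v=w+\zeta(t)\bigl(\eta_1(w)(x(z)-w)+\eta_2(w)(y(z)-w)\bigr).
\]
Each point of $C$ satisfies (a), (b) or (c). Outside a compact set, $C$ coincides
with $\{\xi=0\}$. Hence it extends to a closed submanifold
$C\subset N\times\R^d$, on which $G=h-\widetilde S$ is positive.

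Scaling $\zeta$ down to zero gives an isotopy from $C$ to $N\times\{0\}$. The
quadratic part of $G$ is negative definite, so the inclusion of $\{G\ll0\}$ in
the complement of $C$ is a homotopy equivalence. For $c<\min_CG$, the set
$\{G\le c\}$ lies in this complement. Therefore the inclusion of pairs
\[
(\{G\le c\},\{G\ll0\})\subset(N\times\R^d,\{G\ll0\})
\]
induces zero in every homology theory. This proves {\bf i}.

\medskip

{\bf ii.} We first construct a smooth map $s\colon U\to\R^d$ such that:
\begin{itemize}
\item $s(q)=v$ outside a compact set, and $|s-v|^2\le1100$;
\item $S(q,s(q))<h(q)$ for all $q$;
\item all the eigenvalues of $\partial_vs$ are positive.
\end{itemize}

We have $x_1-y_1\ge1-2\delta$. Consider the piecewise linear function of $v_1$,
with values in $\R^d$, which equals $w_2-y$ for $|v_1-y_1|\le2\delta$, equals
$w_1-x$ for $|v_1-x_1|\le2\delta$, vanishes for $|v_1|\ge100$, and is affine on
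the three remaining intervals. Convolve it with a fixed mollifier supported in
$[-\delta,\delta]$. We get a smooth map $\gamma(z,v_1)=(\gamma_1,\gamma')$ with
$|\gamma|\le23$. Since $y_1<x_1$ and the first coordinate of $w_2$ is smaller
than that of $w_1$, the function $v_1+\gamma_1$ has positive derivative in $v_1$.

Take compactly supported functions $\zeta_1(v'),\zeta_2(v')\in[0,1]$ such that
$\zeta_2=1$ for $|v'|\le100$, $|\nabla\zeta_2|\le1/100$, and $\zeta_1=1$ near
$\supp\zeta_2$. (If $d=1$, they are equal to $1$.) Put
\[
s=v+\zeta(t)\,(\zeta_1\gamma_1,\ \zeta_2\gamma').
\]
Near each point, either $\zeta_1=1$ or $\zeta_2=0$. In both cases $\partial_vs$
is block triangular. Its diagonal blocks are
$1+\zeta\zeta_1\partial_{v_1}\gamma_1>0$ and
$\mathrm{Id}+\zeta\,\gamma'\otimes\nabla\zeta_2$, so its eigenvalues are positive.

Suppose that $t\le5$ and $|s-w_1|\le\delta$. Then $|v'|\le24$, so
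$\zeta_1=\zeta_2=1$. The monotonicity of $v_1+\gamma_1$ gives
$|v_1-x_1|\le\delta$, and then $s-w_1=v-x$. Thus $(q,s(q))$ satisfies (a). In the
same way it satisfies (b) if $t\le5$ and $|s-w_2|\le\delta$, and it satisfies (c)
otherwise. So $s$ has the three properties.

\medskip

Now consider, for $\tau\ge0$,
\begin{equation}\label{Stau}
S_\tau(q,w)=S(q,w)+\tau|w-s(q)|^2 .
\end{equation}
The derivative $\partial_vS_\tau$ is an affine function of $w$, with linear part
$-(\mathrm{Id}+2\tau\,{}^t\partial_vs)$. This matrix is invertible. It follows
that $S_\tau$ is a generating family, and that $w$ is a smooth function of
$(q,p)$ on its critical locus. So $S_\tau$ generates a Legendrian manifold whose
projection to $T^*U$ is embedded. Outside a fixed compact subset of $U$, this
manifold is the zero section.

We obtain a Legendrian isotopy starting at $T$. The contact form takes the value
$\partial_\tau S_\tau\ge0$ on its velocity. For $\tau$ large, $S_\tau$ is strictly
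convex in $w$, so it generates $j^1f$, where
\[
0\le f=\min_wS_\tau\le S(q,s(q))<h
\]
on $U$, and $f=0$ outside $U$. Hence $T\preceq j^1f\preceq j^1(h-c)$ for some
$c>0$. Superposing a vertical translation by $c$ gives a positive isotopy from
$T$ to $j^1h$.
\end{proof}

\section{Sheaves and the proof of Theorem \ref{thm3}}\label{sec3}

\subsection{The sheaf of a Legendrian manifold}
Let $\kk$ be $\Z$ or $\R$. We work in bounded derived categories of sheaves of
$\kk$-modules \cite{KS}, and $\Hom^*$ denotes the morphisms of all degrees. For a
continuous function $f$ on a manifold $M$, let $\kk_f$ be the constant sheaf on
$\{u\ge f(q)\}\subset M\times\R$, extended by zero. Then
\begin{equation}\label{hom}
\Hom^*(\kk_f,\kk_g)=H^*_{\{f\le g\}}(M;\kk),
\end{equation}
because both sides are the cohomology of the pair $(\{u\ge g\},\{g\le u<f\})$.

\medskip

We identify a point $(q,p,u)$ of $J^1(N)$ with the ray through the covector
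$du-p\,dq$ on $N\times\R$. We use two results of Guillermou, Kashiwara and
Schapira \cite[\S3, \S4]{GKS}.

\begin{itemize}
\item[(G1)] A compactly supported contact isotopy $\varphi_\tau$ of $J^1(N)$
induces equivalences $\Phi_\tau$ of the derived category of $N\times\R$. They
move the non-zero part of the microsupport by $\varphi_\tau$, and they do not
change a sheaf outside a compact set.
\item[(G2)] If the isotopy is non-negative along the microsupport of $F$, there
are morphisms $\Phi_\tau F\to\Phi_{\tau'}F$ for $\tau\le\tau'$. They are
compatible with composition and are isomorphisms outside a compact set.
\end{itemize}

\begin{lem}\label{unique}
Let $L\in\Leg$. Up to isomorphism, there is exactly one sheaf $F_L$ on
$N\times\R$ whose microsupport lies in the union of the zero section and the cone
over $L$, which vanishes for $u\ll0$, and which is the constant sheaf $\kk$ for
$u\gg0$.
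\end{lem}

\begin{proof}
By (G1) we may assume that $L=j^10$. Such a sheaf is locally constant off
$\{u=0\}$, so it is zero on $\{u<0\}$ and constant on $\{u>0\}$. As $-du$ is not
in its microsupport, it is the direct image of its restriction to $\{u>0\}$. So
it is the constant sheaf on $\{u\ge0\}$.
\end{proof}

It follows that $F_{j^1f}=\kk_f$ and $\Phi_\tau F_L=F_{\varphi_\tau(L)}$. The
morphisms of (G2) are the continuation morphisms. Over $\R$, we use those
obtained from the integral ones by extension of scalars.

\begin{lem}\label{vanish}
Let $L_\tau$, $\tau\in[0,1]$, be an isotopy in $\Leg$. For each small enough
$\varepsilon>0$ there is $\nu>0$ such that
$\Hom^*(F_{L_\tau},F_{L_{\tau'}}^-)=0$ whenever $|\tau-\tau'|\le\nu$.
\end{lem}

\begin{proof}
Write $L_\tau=\varphi_\tau(j^10)$, with $\varphi_\tau$ compactly supported and
isotopic to the identity. For $\varepsilon$ and $|\tau-\tau'|$ small,
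$\varphi_\tau^{-1}(L_{\tau'}^-)$ is $C^1$-close to $j^10$, so it is of the form
$j^1g$. If $\tau'=\tau$, then $g$ vanishes at $\varepsilon=0$ and
$\partial_\varepsilon g<0$ there, since $\varphi_\tau$ preserves the
coorientation. So $g<0$ for $\tau'=\tau$ and small $\varepsilon>0$, uniformly in
$\tau$. With $\varepsilon$ fixed, this persists for $\tau'$ near $\tau$. By (G1)
and \eqref{hom}, the group in question is $H^*_{\{0\le g\}}(N)=0$.
\end{proof}

\subsection{Toda brackets}
Consider morphisms $A\xrightarrow{a}B\xrightarrow{b}C\xrightarrow{c}D$, of any
degrees, with $ba=0$ and $cb=0$. Their Toda bracket $\langle c,b,a\rangle$ is a
coset, in $\Hom^*(A,D)$, of the homogeneous part of the appropriate degree of
\[
c\circ\Hom^*(A,C)+\Hom^*(B,D)\circ a ,
\]
which is called its indeterminacy \cite{To}. Up to signs, which will play no
role,
\begin{equation}\label{juggle}
\langle c,b,a\rangle\circ a'\subset\langle c,b,aa'\rangle,\qquad
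\langle c'c,b,a\rangle\subset\langle c',cb,a\rangle
\end{equation}
whenever the left sides are defined. An exact functor maps a bracket into the
bracket of the images. Finally, suppose that $a,b,c$ are maps of complexes, that
$cb=0$ strictly, and that $\eta$ is a null-homotopy of $ba$. Then the bracket
contains the class of $\pm c\eta$.

\subsection{Proof of Theorem \ref{thm3}}
Fix $\varepsilon$ and $\nu$ as in Lemma \ref{vanish}, and cut the isotopy into
$l$ steps of duration at most $\nu$. We get continuation morphisms
\[
F_0\xrightarrow{f_1}F_1\xrightarrow{f_2}\cdots\xrightarrow{f_l}F_l ,
\qquad \Hom^*(F_i,F_i^-)=\Hom^*(F_i,F_{i+1}^-)=0,
\]
where $F_0=F_{L_0}$ and $F_l=F_{L_1}$. Put
\[
\kappa_i=f_l\cdots f_{i+1}\colon F_i\to F_l,\qquad
\psi_i=f_i^-\cdots f_1^-\psi\colon F_l\to F_i^- .
\]
The bracket $B_i=\langle\kappa_i^-,\psi_i,\kappa_i\rangle$ is defined, because
$\Hom^*(F_i,F_i^-)$ and $\Hom^*(F_l,F_l^-)$ vanish. For the same reason it has no
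indeterminacy. The bracket
\[
B_i'=\langle\kappa_{i+1}^-,\psi_{i+1},\kappa_i\rangle
\]
is also defined and has no indeterminacy, because $\Hom^*(F_i,F_{i+1}^-)=0$.

By \eqref{juggle}, $B_i'$ contains both $B_i$ and $B_{i+1}\circ f_{i+1}$, up to
sign. Hence $B_i=\pm B_{i+1}\circ f_{i+1}$. Now $B_l$ lies in
$\Hom^*(F_l,F_l^-)=0$. Therefore $B_0=\{0\}$. \qed

\section{The bracket as a linking number}\label{sec4}

\subsection{}
We return to a configuration as in Section \ref{sec2}. For a form $\lambda$ whose
support is bounded below in $v_1$, let $I\lambda$ be the integral of
$\iota_{\partial/\partial v_1}\lambda$ from $-\infty$ to $v_1$. Then
$dI+Id=\mathrm{id}$.

Say that a closed $d$-form $\lambda$ on $O\times\R^d$ is {\em carried by $X$} if:
\begin{itemize}
\item it is supported in $\{(z',v):\dist(v,X_{\varrho(z')})\le1\}$;
\item its class in the cohomology with supports in this set comes from an
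integral class;
\item its integral over each fiber $\R^d$ is $1$.
\end{itemize}
Forms carried by $Y$ are defined in the same way. If $\lambda$ is carried by $X$
and $\mu$ by $Y$, then $\mu\wedge I\lambda$ is closed, and we put
\[
\Lk(\lambda,\mu)=\Bigl[\int_{\R^d}\mu\wedge I\lambda\Bigr]\in H^{d-1}(O;\R).
\]

\begin{prop}\label{rigid}
Let $h$ be a smooth function on $N$ with $h\le h_0+\frac14$ on $U$. If
$T\preceq j^1h$, then there are forms $\lambda$ and $\mu$, carried by $X$ and $Y$
respectively, such that $\Lk(\lambda,\mu)=0$.
\end{prop}

We shall compute with differential forms. On $U\times\R$, the sheaf $\R_f$ is
resolved by $\mathrm{pr}^{-1}\Omega_U^*\otimes\R_f$. Multiplication by a form
supported in $\{f\le g\}$ maps the resolution of $\R_f$ to that of $\R_g$.
Composition of these maps is the wedge product, and their differential is the
exterior derivative. A closed form gives the morphism which corresponds to its
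class under \eqref{hom}.

\subsection{Proof of Proposition \ref{rigid}}
Put $g=h+\frac14$, so that \eqref{incl} holds. Continue the isotopy by a
vertical translation from $j^1h$ to $j^1g$. Write $F=F_T$. The continuation
morphism $\kappa\colon F\to\kk_g$ factors through $\kk_h$.

\medskip

\noindent{\bf Step 1. Two forms defined by $\kappa$.}
Let $\pi$ be the projection along $\R^d$, the fiber of the generating family. By
the microsupport estimate for proper direct images \cite[Prop.~5.4.4]{KS} and
Lemma \ref{unique}, $F=R\pi_*\kk_{\widetilde S}$. Over $U$, the restriction
morphism $F\to R\pi_*\kk_S$ is an isomorphism. Indeed, over a point where the two
families differ, each has a single critical point, with value $0$, so its
non-empty sublevel sets are contractible.

The Gysin morphisms of the submanifolds $\{w=w_j\}$ therefore give, over $U$,
\[
\rho_j\colon\kk_{r_j}[-d]\to F,\qquad
\lambda_j=\kappa\rho_j\in H^d_{\{r_j\le g\}}(U;\kk).
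\]
The class $\lambda_j$ comes from an integral class supported in $\{r_j\le h\}$,
which lies in the interior of $\{r_j\le g\}$. So over $\R$ it is represented by a
closed form supported in $\{r_j\le g\}$. We denote this form by $\lambda_j$ too.

By Verdier duality and \eqref{hom}, over $U$ the morphism $\kappa$ is a class in
$H^d_{\{S\le g\}}(U\times\R^d;\Z)$, and $\lambda_j$ is its restriction to
$\{w=w_j\}$. The set $\{S\le g\}$ lies in a tube $\{|w-v|\le R\}$. As $\kappa$ is
an isomorphism for $u\gg0$, this class has integral $\pm1$ in $w$. So it becomes
the Thom class of the tube, up to sign. Hence $\lambda_j$ has integral $\pm1$ in
$v$.

From now on $\kk=\R$.

\medskip

\noindent{\bf Step 2. Three groups vanish.}
Over $U$, for every $\varepsilon>0$,
\begin{equation}\label{three}
\Hom^*(\R_g,\R_g^-)=\Hom^*(\R_{r_1},\R_{r_2}^-)=\Hom^*(\R_{r_1},F^-)=0 .
\end{equation}
By \eqref{hom}, the first group is cohomology with empty support, and the second
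is cohomology with support in the half-space $\{2v_1\ge\varepsilon\}$. By
adjunction, the third is the cohomology of the pair
$(U\times\R^d,\{S-r_1<\varepsilon\})$. The function $S-r_1$ is affine in $v$. It
is not constant in $v$ if $w\ne w_1$, and it vanishes if $w=w_1$. So the open set
$\{S-r_1<\varepsilon\}$ has non-empty convex fibers over the $(z,w)$-space, and
its inclusion in $U\times\R^d$ is a homotopy equivalence.

\medskip

\noindent{\bf Step 3. The morphism $\psi$.}
Let $\theta(t)$ be a smooth function which is equal to $1$ on $[2.1,3.9]$ and is
supported in $[1.9,4.1]$. Let $\vartheta$ be a smooth function on $\{t<6\}$ which
is equal to $1$ near $X^+$, and to $0$ near $Y^+$ and for $|v|\ge30$. Put
$\alpha=\theta(t)\vartheta$.

By \eqref{phase} and \eqref{incl}, the set $X^+\cap\{r_2\le g\}$ does not meet
$\{t\in\supp\theta'\}$. Hence $\alpha$ is locally constant near $\{r_2\le g\}$,
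and $d\alpha$ has compact support in $\{g<r_2\}$. Fix $\varepsilon\in(0,1)$ so
small that Theorem \ref{thm3} applies and that this support lies in
$\{g\le r_2-\varepsilon\}$. Then $d\alpha$ defines a morphism of degree one
\[
\bar\psi\colon\R_g\to\R_{r_2}^- .
\]
It factors through the restriction of $\R_g$ to $\supp d\alpha\times\R$, which is
closed in $N\times\R$. Therefore $\rho_2^-\bar\psi$ extends to a morphism
$\psi\colon\R_g\to F^-$ on $N\times\R$.

By Theorem \ref{thm3}, the bracket $\langle\kappa^-,\psi,\kappa\rangle$ contains
$0$. Restrict it to $U$ and compose with $\rho_1$. By \eqref{juggle},
\[
0\in\langle\kappa^-,\rho_2^-\bar\psi,\lambda_1\rangle\supset
\langle\lambda_2^-,\bar\psi,\lambda_1\rangle .
\]
By \eqref{three}, the bracket on the right is defined and the one on the left has
no indeterminacy. We conclude that
\begin{equation}\label{massey}
\langle\lambda_2^-,\bar\psi,\lambda_1\rangle=\{0\}.
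\end{equation}

\medskip

\noindent{\bf Step 4. Computation of the bracket.}
By \eqref{incl}, over $\{t<4.5\}$ the form $\lambda_1$ is the sum of a closed
form $\lambda_X$ supported in $X^+$ and of a closed form supported in $Y^+$. We
have $\lambda_2\wedge d\alpha=0$, and
\[
d\alpha\wedge\lambda_1=d\theta\wedge\lambda_X=d\eta,\qquad\text{where }
\eta=-d\theta\wedge I\lambda_X .
\]
By \eqref{phase}, $\eta$ is supported in $\{v_1\ge1\}$, hence in
$\{r_1\le r_2-\varepsilon\}$. So it is a null-homotopy of $\bar\psi\lambda_1$,
and the bracket \eqref{massey} contains the class of $\pm\lambda_2\wedge\eta$.
Enlarging the supports, we get
\[
[\lambda_2\wedge d\theta\wedge I\lambda_X]=0
\quad\text{in }H^{2d}_{\{r_1\le g\}}(U;\R).
\]

Restrict this equality to $E=\{z'\in O,\ z_m>0,\ 1<t<3\}$. With the coordinate
$t=100z_m^2$, we have $E=O\times(1,3)\times\R^d$. The set $\{r_1\le g\}\cap E$ is
the disjoint union of its closed parts in $X^+$ and in $Y^+$. Call the second
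part $\Gamma$. By \eqref{phase} and \eqref{incl}, $\Gamma$ stays away from $t=1$
and $t=3$, so it is proper over $O$.

On $E$, the form $d\theta$ is supported in $\{|t-2|\le0.1\}$, where $\lambda_2$
is supported in $Y^+$. Hence our form is supported in $\Gamma$, and its class
vanishes in $H^{2d}_\Gamma(E;\R)$. We may now integrate it in $(t,v)$. The form
$\int_{\R^d}\lambda_2\wedge I\lambda_X$ is closed on $O\times[1.9,2.1]$, and
$\int_{1.9}^{2.1}d\theta=1$. So its restriction to $O\times\{2\}$ is exact.

Let $\lambda$ and $\mu$ be the restrictions of $\lambda_X$ and $\lambda_2$ to
$\{t=2\}\subset E$, translated by $-12e$. The form $\mu$ has fiber integral
$\pm1$ by Step 1. So has $\lambda$, because the fiber integral of $\lambda_X$
does not depend on $t$, and $\lambda_X=\lambda_1$ near $t=1$. After changing
signs if necessary, $\lambda$ and $\mu$ are carried by $X$ and $Y$, and
$\Lk(\lambda,\mu)=0$. \qed

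\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec5}

\subsection{Proof of Theorem \ref{thm1}}
Take $d=1$ and $m=n-1$. Let $K$ be a point, with $X=\{-2\}$ and $Y=\{2\}$. If
$\lambda$ is carried by $X$ and $\mu$ by $Y$, then $I\lambda=1$ on the support of
$\mu$. So $\Lk(\lambda,\mu)=\pm1$.

Choose a smooth $h$ with $|h-h_0|\le\frac14$. By Proposition \ref{rigid} and
Example \ref{ex}, there is no non-negative isotopy from $j^10$ to $T_h$. By
Proposition \ref{flex}\,{\bf i}, the Viterbo numbers of $T_h$, over all fields,
lie in some interval $[c,c']$ with $c>0$.

Let $\phi$ be a compactly supported diffeomorphism of $\R$ which fixes $0$ and
maps $[c,c']$ into $(1-\varepsilon,1+\varepsilon)$. The contactomorphism
\[
(q,p,u)\mapsto(q,\phi'(u)p,\phi(u))
\]
fixes $j^10$ and preserves $\Leg$ and its order. The image $L$ of $T_h$ is
generated by $\phi\circ(h-\widetilde S)$, so its Viterbo numbers are the images
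under $\phi$ of those of $T_h$. \qed

\begin{rem}
The Thom class of the submanifold $C$ in the proof of Proposition
\ref{flex}\,{\bf i} defines a morphism $F_T\to\Z_h$ which is an isomorphism for
$u\gg0$. So this example also passes the linear test given by sheaves.
\end{rem}

\subsection{From equations to configurations}\label{dioph}
By Matiyasevich's theorem \cite{Ma}, no algorithm decides whether a polynomial
equation has an integer solution. By adding unknowns, one turns such an equation
into a system of quadratic equations in $a_1,\dots,a_r$. Introduce $a_0=b_0=1$,
unknowns $b_1,\dots,b_r$, and the equations $a_ib_0-a_0b_i=0$. We see that no
algorithm decides whether a system
\begin{equation}\label{system}
a_0=b_0=1,\qquad\sum_{i,j=0}^rc^l_{ij}\,a_ib_j=0\quad(l=1,\dots,l_0),
\end{equation}
with $c^l_{ij}\in\Z$, has an integer solution.

\medskip

Take $d=5$, so that $m-1=n-6\ge9$. In $\R^5$, with basis $e=e_1,\dots,e_5$,
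consider two round $2$-spheres of radius $4$:
\begin{itemize}
\item $\Sigma_1$, centered at $2e$, in the span of $e_1,e_2,e_3$;
\item $\Sigma_2$, centered at $-2e$, in the span of $e_1,e_4,e_5$.
\end{itemize}
They are at distance $4$, and their linking number is $\pm1$. Their base points
are $x_0=6e$ and $y_0=-6e$. We have
\begin{equation}\label{wedge}
\langle x-y,e\rangle\ge4\quad\text{for }(x,y)\in
(\Sigma_1\times\{y_0\})\cup(\{x_0\}\times\Sigma_2).
\end{equation}

Start with a wedge of oriented $2$-spheres $A_0,\dots,A_r,B_0,\dots,B_r$. For
each $l$, attach a $4$-cell $D_l$ along the sum of Whitehead products
$\sum c^l_{ij}[A_i,B_j]$. Call the result $K'$. Put
\[
P_X=A_0\vee B_0\vee\dots\vee B_r,\qquad P_Y=A_0\vee\dots\vee A_r\vee B_0 .
\]
Let $f_X\colon P_X\to\Sigma_1$ be a based map which has degree $1$ on $A_0$ and
is constant on the $B_j$. Let $f_Y\colon P_Y\to\Sigma_2$ be a based map which has
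degree $1$ on $B_0$ and is constant on the $A_i$.

Let $K$ be obtained from $K'$ by attaching two cylinders $P_X\times[0,1]$ and
$P_Y\times[0,1]$ along their ends at $0$. It is a polyhedron of dimension $4$,
which we embed in $\R^9\subset\R^{m-1}$. For $k=(k',c)\in P_X\times[0,1]$, put
\[
X_k=\{v\in\Sigma_1:|v-f_X(k')|\le8(1-c)\},
\]
and put $X_k=\Sigma_1$ for all other $k$. Define $Y_k$ in the same way with $P_Y$,
$f_Y$ and $\Sigma_2$. This is a configuration.

\begin{lem}\label{encode}
{\bf i.} This configuration has a pair of sections.

{\bf ii.} If \eqref{system} has an integer solution, there is a pair of sections
with $\langle x-y,e\rangle\ge1$.

{\bf iii.} If $\Lk(\lambda,\mu)=0$ for some $\lambda$ carried by $X$ and some
$\mu$ carried by $Y$, then \eqref{system} has an integer solution.
\end{lem}

\begin{proof}
To get a pair of sections, it is enough to extend $f_X$ and $f_Y$ to maps
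$x\colon K'\to\Sigma_1$ and $y\colon K'\to\Sigma_2$. One then composes with the
projections of the cylinders.

\medskip

{\bf i.} Extend $f_X$ by a constant on $A_1,\dots,A_r$. It kills every
$[A_i,B_j]$, so it extends over the $4$-cells. The same applies to $f_Y$.

\medskip

{\bf ii.} Map $A_i$ to $\Sigma_1\times\{y_0\}$ with degree $a_i$, and $B_j$ to
$\{x_0\}\times\Sigma_2$ with degree $b_j$, using $f_X$ on $A_0$ and $f_Y$ on
$B_0$. The Whitehead product is bilinear. So the attaching map of $D_l$ is sent
to $(\sum c^l_{ij}a_ib_j)[\Sigma_1,\Sigma_2]=0$ in $\pi_3(\Sigma_1\vee\Sigma_2)$.
The map therefore extends to $K'\to\Sigma_1\vee\Sigma_2$, and we conclude by
\eqref{wedge}.

\medskip

{\bf iii.} Let $\tau_i$ be a Thom form of $\Sigma_i\subset\R^5$. Let $\sigma_i$
be an area form of $\Sigma_i$ of total area $1$, pulled back to a tubular
neighborhood. By the Thom isomorphism,
\[
[\lambda]=[\tau_1\wedge(\sigma_1+a)],\qquad[\mu]=[\tau_2\wedge(\sigma_2+b)]
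\]
in the cohomology with supports near $O\times\Sigma_1$ and $O\times\Sigma_2$
respectively. Here $a$ and $b$ are closed $2$-forms on $O$ with integer periods.

Over $P_X\times\{1\}$, the class of $\lambda$ is supported in the balls of radius
$1$ centered on the graph of $f_X$. It is thus the Thom class of this graph,
which is $\tau_1(\sigma_1+f_X^*\sigma_1)$. Hence $a(A_0)=1$ and $a(B_j)=0$. In
the same way, $b(B_0)=1$ and $b(A_i)=0$.

If we add to $\lambda$ the differential of a form $\xi$ supported within distance
$3/2$ of $O\times\Sigma_1$, then $I\lambda$ changes by $\xi-dI\xi$, and
$\mu\wedge\xi=0$. So $\Lk$ does not change. The same holds for $\mu$, by
integration by parts. We may therefore compute $\Lk$ with the two forms above.
The only term of degree $5$ along the fiber gives
\[
\Lk(\lambda,\mu)=\pm[a\wedge b]\int_{\R^5}\tau_2\wedge I\tau_1=\pm[a\wedge b],
\]
since the integral is the linking number of $\Sigma_1$ and $\Sigma_2$, up to
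sign.

Cup products in $K'$ are dual to the Whitehead products used as attaching maps.
So the value of $[a\wedge b]$ on the cycle $D_l$ is, up to sign,
\[
\sum c^l_{ij}\bigl(a(A_i)b(B_j)+a(B_j)b(A_i)\bigr)=\sum c^l_{ij}\,a(A_i)\,b(B_j).
\]
Thus $a_i=a(A_i)$ and $b_j=b(B_j)$ solve \eqref{system}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Let $U$ be an open hemisphere of $S^n$, identified with $\R^n$ by central
projection. Let $T$ be the manifold of \ref{defT} for $d=5$, built from computable
bump functions. It does not depend on the system \eqref{system}.

The construction of \ref{dioph} is effective. Whitehead products and their sums
have explicit simplicial representatives (see \cite{CKMVW}), so a triangulation
of $K$ can be computed from the $c^l_{ij}$. So can a linear embedding of $K$ in
$\R^9$, a piecewise linear retraction $\varrho$, and a function $t_0$. The
function $h_0$ is then given by explicit formulas, with a computable modulus of
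continuity. Hence we can compute a polynomial $h$ with $|h-h_0|\le\frac14$ on
$S^n$.

By Lemma \ref{encode}\,{\bf i} and Proposition \ref{flex}\,{\bf i}, the Viterbo
numbers of $T_h$ are positive. If \eqref{system} has a solution, then Lemma
\ref{encode}\,{\bf ii} and Proposition \ref{flex}\,{\bf ii} give a positive
isotopy from $T$ to $j^1h$. If it has none, then Proposition \ref{rigid} and
Lemma \ref{encode}\,{\bf iii} exclude even a non-negative isotopy. An algorithm
as in the statement would therefore decide the solvability of \eqref{system}.
\qed

\section{Hofer's distance}\label{sec6}

We prove Theorem \ref{thm4}. The distance $d_H$ is the infimum of
$\int\operatorname{osc}H_\tau\,d\tau$ over the Hamiltonians which carry one
Lagrangian to the other. One may take the oscillation along the moving Lagrangian
only \cite[Prop.~1.2]{Us}.

\medskip

Put $R_1=34+\max|\partial_w\chi|$ and fix an integer $M\ge1300+R_1^2/2$. Let
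$\beta_2\colon S^n\to[0,1]$ be a computable smooth function with maximum $1$,
supported outside $\overline U$. Given a system \eqref{system}, compute a
polynomial $h$ within $1/100$ of $h_0+(M-1300)\beta_2$. Write
$D=d_H(\Lambda,\operatorname{graph}dh)$.

\medskip

Suppose that the system has a solution, and consider the family \eqref{Stau}. At
a fiberwise critical point, $(1+2\tau)(w-s)=v-s-\partial_w\chi$. So the
Hamiltonian $\partial_\tau S_\tau=|w-s|^2$ lies between $0$ and
$R_1^2/(1+2\tau)^2$. Let
\[
A(\tau)=\int_0^\tau\frac{R_1^2\,d\tau'}{(1+2\tau')^2}\le\frac{R_1^2}2 .
\]
Outside $U$, replace the zero section at time $\tau$ by $j^1(A(\tau)\beta_2)$. We
reach $j^1(f+A\beta_2)$ by a path of embedded Lagrangians of length at most $A$,
where $A$ is the final value of $A(\tau)$. The function $h-f-A\beta_2$ takes
values in $[0,M-A+\frac1{100}]$. Linear interpolation to $h$ now gives
\[
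D\le M+0.01 .
\]

Suppose that the system has no solution. A Hamiltonian isotopy from $\Lambda$ to
the graph of $dh$ lifts to a Legendrian isotopy from $T$ to $j^1h$, after
adjusting its Hamiltonian by a constant. Let $k_-$ and $k_+$ be the time
integrals of the minimum and of the maximum of the contact form on the velocity.
The length of the isotopy is $k_+-k_-$. Superposing vertical translations, we get
for every $c>0$
\[
T\preceq j^1(h-k_-+c),\qquad j^1(h-k_+-c)\preceq T .
\]
By Proposition \ref{rigid} and Lemma \ref{encode}\,{\bf iii}, the first relation
forces $-k_-\ge\frac14-\frac1{100}$.

The second relation gives a morphism $\Z_{h-k_+-c}\to F_T$ which is an
isomorphism for $u\gg0$. Over a point where $\beta_2=1$, the sheaf $F_T$ is the
constant sheaf on $\{u\ge0\}$, so $h-k_+-c\le0$ at that point. Thus
$k_+\ge M-\frac1{100}$, and
\[
D\ge M+0.23 .
\]

An approximation of $D$ within $1/10$ distinguishes the two cases, and so decides
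the solvability of \eqref{system}. \qed

\end{document}
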